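# On the stability and instability of small stationary Navier–Stokes flows in two dimensional exterior domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study stationary flows of size $O(\epsilon/|x|)$ outside an obstacle in the plane. Unlike in three dimensions, they can be unstable however small $\epsilon$ is: a small flow without flux is unstable whenever its Stokes approximation has both a torque and a stresslet. For flows asymptotic to a vortex with a source or a sink, we find the asymptotically sharp stability threshold for obstacles of arbitrary shape. On the stable side we prove $L^q$-$L^r$ estimates and nonlinear stability.

## 1. Introduction and main results

Throughout the paper $\mathcal O\subset\mathbb R^2$ is a bounded, simply connected domain with smooth boundary which contains the origin. We put $K=\overline{\mathcal O}$ and $\Omega=\mathbb R^2\setminus K$, and choose the unit of length so that $\operatorname{diam}K=1$. Let $V$ be a stationary Navier–Stokes flow in $\Omega$, driven by a force or by boundary data. A disturbance $u$ of $V$ satisfies

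$$
\left\{\begin{aligned}
&u_t-\Delta u+V\cdot\nabla u+u\cdot\nabla V+u\cdot\nabla u+\nabla p=0,\quad \operatorname{div}u=0&&\text{in }\Omega\times(0,\infty),\\
&u|_{\partial\Omega}=0,\qquad u(\cdot,0)=u_0 .
\end{aligned}\right.\tag{NS}
$$

We ask whether a small flow with the scale-critical decay $V=O(|x|^{-1})$ is stable.

In three dimensions it is, by the work of Heywood [11] and of Borchers and Miyakawa [2]. Their arguments use Hardy's inequality, which fails in plane exterior domains, and in the plane only special cases have been settled. Guillod [7] treated centrally symmetric disturbances, and also the case $\alpha=0$ of Hamel's flows [9]

$$V_{\alpha,\gamma}=\frac{\alpha x^\perp+\gamma x}{|x|^2},\qquad x^\perp=(-x_2,x_1).$$

Maekawa [17] proved the stability of $V_{\alpha,0}$ outside a disk for small $\alpha$, using an explicit formula for the resolvent. In [18] he added a flux as a perturbation, for data in $L^2\cap L^q$ with $q<2$ (see the account in [13]). Higaki extended [17] to obstacles whose distance from a disk is bounded by a power of $|\alpha|$ [12], and to the disk with suction, $\gamma\le0$ [13]. The case of injection, $\gamma>0$, and the case of a general obstacle are stated as open problems in [13, Remark 1.2]. We know of no earlier example of instability among small flows.

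In this paper we answer the general question in the negative, and we determine the stability threshold in the two problems of [13].

Our starting point is the scheme used by Yamaguchi [22], after Iwashita [14]. A whole space solution is joined to an estimate near the obstacle by a cut-off with Bogovskiĭ's correction. This gives $L^q$-$L^r$ estimates, to which Kato's argument [15] applies. We carry out the cut-off in the resolvent problem at two radii, $1$ and $|\lambda|^{-1/2}$. The estimate near the obstacle then reduces to the invertibility of a $2\times2$ matrix. Where this matrix is uniformly invertible we obtain decay, and where it is singular we obtain an eigenvalue.

We now fix the notation. We write $B_\rho=\{|x|<\rho\}$ and $A_\rho=\{\rho<|x|<2\rho\}$. The polar coordinates are $(r,\theta)$, with frame $e_r,e_\theta$, and $\langle v\rangle_r$ is the mean of $v$ over $|x|=r$. The norm of $L^q$ is $\|\cdot\|_q$, with $\|\cdot\|=\|\cdot\|_2$. For a set $E$, $\|\cdot\|_E$ is the norm of $L^2(E)$. The pairing $(f,g)=\int f\cdot g$ is bilinear. Functions on $\Omega$ are extended by zero. We set

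$$[V]_\kappa=\sup_\Omega|x|^\kappa\big(|x||V|+|x|^2|\nabla V|\big),\qquad [V]=[V]_0 .$$

The field $V$ is always real and solenoidal, with $[V]<\infty$. Let $P$ be the Helmholtz projection onto $L^2_\sigma(\Omega)$, and let

$$Lu=P(-\Delta u+V\cdot\nabla u+u\cdot\nabla V),\qquad \operatorname{Dom}(L)=H^2\cap H^1_0\cap L^2_\sigma(\Omega).$$

This is a relatively compact perturbation of the Stokes operator, so $-L$ generates an analytic semigroup. It is classical that for $u_0\in L^2_\sigma$ problem (NS) has a unique global solution in the energy class. This solution depends continuously on $u_0$ on bounded time intervals, is continuous in $H^1$ if $u_0\in H_0^1$, and satisfies

$$u(t)=e^{-tL}u_0-\int_0^te^{-(t-s)L}P(u\cdot\nabla u)(s)\,ds.\tag{INT}$$

The shape of the obstacle enters through one number. Let $\dot H$ be the Hilbert space of real solenoidal fields $\psi$ on $\mathbb R^2$ with $\psi=0$ on $K$ and $\nabla\psi\in L^2$. Define a symmetric matrix $\mathsf C$ by

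$$T\cdot\mathsf CT=4\pi\sup\big\{(T\cdot\langle\psi\rangle_1)^2:\ \psi\in\dot H,\ \|\nabla\psi\|\le1\big\},\qquad T\in\mathbb R^2 .$$

Write its eigenvalues as $c_\Omega\pm d$ with $d\ge0$, and put

$$\beta_\Omega=\Big(\frac1{16}+\frac{d^2}{\pi^2}\Big)^{1/2}.$$

Lemma 2.2 gives $1/4\le\beta_\Omega<0.51$. For a disk centered at the origin, $\beta_\Omega=1/4$.

Our first result concerns flows which approach $V_{\alpha,\gamma}$ at infinity.

**Theorem 1.1** (Threshold for the $L^q$-$L^r$ estimates). *Given $\kappa,\nu>0$, there is $\epsilon_0=\epsilon_0(\Omega,\kappa,\nu)>0$ with the following property. Let $V=V_{\alpha,\gamma}+W$, where $(\alpha,\gamma)\ne(0,0)$ and $|\alpha|+|\gamma|+[W]_\kappa\le\epsilon_0$. Put*

$$\beta=1-\frac{4\gamma}{\alpha^2+\gamma^2}.$$

(i) *Suppose $|\beta|\ge\beta_\Omega+\nu$, and let $1<q\le2\le r<\infty$. There is $C=C(\Omega,V,q,r)$ such that, for $t>0$ and $f\in L^2\cap L^q(\Omega)$,*

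$$\|e^{-tL}Pf\|_r\le Ct^{-\frac1q+\frac1r}\|f\|_q,\qquad\|\nabla e^{-tL}Pf\|_2\le Ct^{-\frac1q}\|f\|_q .$$

(ii) *Suppose $|\beta|\le\beta_\Omega-\nu$. Then $-L$ has an eigenvalue $\lambda$ with*

$$C^{-1}e^{-8\pi/|\alpha|}\le\operatorname{Re}\lambda\le|\lambda|\le Ce^{-8\pi/|\alpha|},\qquad C=C(\Omega,\nu).$$

If $\gamma\le0$, then $\beta\ge1$, so (i) holds for every obstacle. With injection, (i) holds except in a thin cusp around $\gamma=\alpha^2/4$. For the disk the unstable cusp is asymptotically

$$\tfrac3{16}\alpha^2<\gamma<\tfrac5{16}\alpha^2 .$$

Thus even for the disk, no stability theorem can hold under smallness of $|\alpha|+|\gamma|$ alone.

The second result shows that no flux is needed for instability. By separation of variables, an exterior Stokes flow with zero flux and decay $O(r^{-1})$ has the form

$$V_*=\frac{a\,e_\theta+\sigma\cos(2\theta-\theta_0)\,e_r}{r}+O(r^{-2}).\tag{1.1}$$

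Here $a$ measures the torque and $\sigma$ the stresslet.

**Theorem 1.2** (Instability without flux). *Let $V^\epsilon$ be a sequence of fields, indexed by $\epsilon\to0^+$, with zero flux through $\partial\Omega$ and $[V^\epsilon]=O(\epsilon)$. Suppose that they solve the unforced stationary Navier–Stokes equations in a fixed region $|x|>R_0\ge1$, and that $V^\epsilon/\epsilon$ converges there locally uniformly to the Stokes flow (1.1). If $a\sigma\ne0$, then for all small $\epsilon$ the operator $-L$ associated with $V^\epsilon$ has a positive eigenvalue.*

*For every obstacle there is such a sequence with $V^\epsilon=0$ on $\partial\Omega$, driven by forces which are supported in $A_1$ and tend to zero in $C^\infty$.*

The convergence of $V^\epsilon/\epsilon$ always holds along a subsequence, so the essential hypothesis is $a\sigma\neq0$. Both theorems carry over to (NS).

**Theorem 1.3** (Nonlinear problem).

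(i) *Under the assumptions of Theorem 1.1 (i), if $\|u_0\|_2$ is small enough, depending on $\Omega$ and $V$, then*

$$\sup_{t>0}\|u(t)\|_2\le C\|u_0\|_2,\qquad\lim_{t\to\infty}\big(\|u(t)\|_2+t^{1/2}\|\nabla u(t)\|_2\big)=0 .$$

(ii) *Suppose that $-L$ has an eigenvalue with positive real part, as in Theorems 1.1 (ii) and 1.2. There are $c>0$ and $u_*\in\operatorname{Dom}(L)$ such that, for every small $\delta>0$, the solution with $u_0=\delta u_*$ satisfies $\sup_t\|u(t)\|_2\ge c$.*

**Remark 1.4.** A near resonance at exponentially small $|\lambda|$ was noticed in [17, 12], and it is the obstruction to general domains described in [13]. Our proof locates the resonances and finds when they become eigenvalues. We do not decide the band $\big||\beta|-\beta_\Omega\big|<\nu$, whose width can be taken to tend to zero with the size of $V$. Nor do we treat large disturbances.

Section 2 collects the cut-off and the estimates for the Stokes system. Theorems 1.1, 1.2 and 1.3 are proved in Sections 3, 4 and 5.

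## 2. Preliminaries

We fix $\mu\in(0,1/4]$. Unless otherwise stated, $C$ depends only on $\Omega$ and $\mu$. Let

$$H=\{u\in H^1(\mathbb R^2):\ \operatorname{div}u=0,\ u\text{ is constant on }K\}.$$

We denote this constant by $u_K$, and the compactly supported elements of $H$ by $H_c$. Fix $\chi\in C_0^\infty(B_2)$ with $\chi=1$ near $\overline{B_1}$, and put $\chi_\rho=\chi(\cdot/\rho)$. Let $\mathbb B_\rho$ be Bogovskiĭ's right inverse of the divergence on $A_1$, rescaled to $A_\rho$. Its boundedness ([1], [6, Chapter III]) gives the following lemma.

**Lemma 2.1.** *If $v$ is solenoidal in $B_{2\rho}$, then $\Pi_\rho v=\chi_\rho v-\mathbb B_\rho[\nabla\chi_\rho\cdot v]$ is solenoidal, equals $v$ in $B_\rho$, and vanishes outside $B_{2\rho}$. For $k=1,2$, the operator $\Pi_\rho$ preserves $H^k$ regularity, and*

$$\sum_{j\le k}\rho^j\|\nabla^j\Pi_\rho v\|_{A_\rho}\le C\sum_{j\le k}\rho^j\|\nabla^jv\|_{A_\rho}.$$

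Let $X$ be the space of real solenoidal $\Phi\in H^1_{\rm loc}(\mathbb R^2)$ with $\Phi=0$ on $K$ and $\|\Phi\|_X=\|r^{-\mu}\nabla\Phi\|<\infty$. Integration along rays gives, for $R\ge2$ and $\rho\ge1$,

$$\|r^{-1-\mu}\Phi\|_{B_R}\le C\|r^{-\mu}\nabla\Phi\|_{B_R},\quad\|r^{-1}\Phi\|_{B_R}\le C\log R\,\|\nabla\Phi\|_{B_R},\quad|\langle\Phi\rangle_\rho|\le C\rho^\mu\|\Phi\|_X.\tag{2.1}$$

We use two published weighted estimates. The Stein–Weiss inequality [21] gives $\|r^{-\mu}(r^{-1}*g)\|\le C\|r^{1-\mu}g\|$. By Stein's theorem [20], a singular integral which is bounded on $L^2$ and has kernel $O(|x-x'|^{-2})$ is bounded on $L^2(r^{-2\mu}dx)$.

We normalize the fundamental solution of the Stokes system as

$$S(x)=(\log r+\tfrac12)I-e_r\otimes e_r .$$

Then $\langle S\rangle_r=(\log r)I$, and $(\nabla SF,\nabla\psi)=-4\pi F\cdot\psi(0)$ for solenoidal test fields $\psi$.

Following Kondrat'ev [16], we also use the variable $y=\log r$. Write $\Phi\in X$ as $\nabla^\perp(rh)$, where $h=\sum h_n(y)e^{in\theta}$ vanishes on $K$. By Hardy's inequality, $h$ and its derivatives up to order two belong to $e^{\mu y}L^2(dy\,d\theta)$. If $-\Delta\Phi+\nabla p=g$ for $r>1$, and $k=r^2g$, then taking the curl gives

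$$p_n(\partial_y)h_n=-(\partial_y-1)k_{\theta,n}+in\,k_{r,n},\qquad p_n(s)=\big((s-1)^2-n^2\big)\big((s+1)^2-n^2\big).\tag{2.2}$$

Note that $|k|^2dy\,d\theta=|rg|^2dx$. If we identify real vectors with complex numbers, then

$$\langle\Phi\rangle_{e^y}=i(\partial_y+2)h_{-1}.\tag{2.3}$$

**Lemma 2.2.** *Let $T\in\mathbb R^2$ and $r^{1-\mu}g\in L^2(\Omega)$. There is a unique $\Phi\in X$ with*

$$(\nabla\Phi,\nabla\psi)=(g,\psi)-4\pi T\cdot\psi_K\qquad(\psi\in H_c),\tag{2.4}$$

*and $\|\Phi\|_X\le C(|T|+\|r^{1-\mu}g\|)$. If $g=0$, then $\langle\Phi\rangle_{e^y}=(y+\mathsf C)T$ for $y\ge0$. Moreover $0\le\mathsf C\le2\log4$, so that $d\le\log4$.*

*Proof.* First let $T=0$. Put $\Phi_0=-\frac1{4\pi}\int(S(x-x')-S(x'))g(x')\,dx'$, adjusted by a constant so that $\langle\Phi_0\rangle_1=0$. The Stein–Weiss inequality bounds $\|r^{-\mu}\nabla\Phi_0\|$. Let $\phi\in\dot H$ solve $(\nabla\phi,\nabla\psi)=(\nabla\Pi_1\Phi_0,\nabla\psi)$ for all $\psi\in\dot H$. Since $\psi-\psi_K\in\dot H$ for real $\psi\in H_c$, the field $\Phi_0-\Pi_1\Phi_0+\phi$ solves (2.4), and it satisfies the estimate.

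Next let $g=0$. The average $S_1$ of $S(\cdot-x')$ over $|x'|=1$ vanishes in $B_1$, and equals $S+r^{-2}(e_r\otimes e_r-\frac12I)$ outside. Let $\phi_T\in\dot H$ represent the functional $4\pi T\cdot\langle\psi\rangle_1$. Then $\Phi=S_1T+\phi_T$ solves (2.4). Since $4\pi T'\cdot\langle\phi_T\rangle_1=(\nabla\phi_{T'},\nabla\phi_T)$, we have $\langle\Phi\rangle_1=\mathsf CT$.

By (2.2) and (2.3), any solution in $X$ with $g=0$ has the form $SF+c+O(r^{-1})$, where the remainder has gradient $O(r^{-2})$. Its circular mean is exactly $yF+c$ for $y\ge0$. Testing with $\Pi_\rho e$, for a constant vector $e$ and $\rho\to\infty$, gives $F=T$. This proves the formula for the mean. If $T=0$, testing with $\Pi_\rho\Phi$ gives $\Phi=0$, which is uniqueness.

Finally, let $v$ be the Green function of $\Omega$ with pole at infinity, minus $\log^+r$. Then $(\nabla v,\nabla\psi)=2\pi\langle\psi\rangle_1$ for scalar $\psi$ which vanish on $K$ and have finite Dirichlet integral. Also $\|\nabla v\|^2=-2\pi\log\operatorname{cap}K$. By the Cauchy–Schwarz inequality, $\mathsf C\le-2\log\operatorname{cap}K$. A continuum satisfies $\operatorname{cap}K\ge\frac14\operatorname{diam}K$ [19, Section 5.3], and the bound follows. ∎

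We turn to the resolvent. With Euler's constant $\gamma_E$, we parametrize the spectral parameter by

$$\lambda=\lambda(\ell,\zeta)=\big(2e^{\zeta-\gamma_E}/\ell\big)^2,\qquad \ell\ge2,\qquad\zeta\in Q=\{|\operatorname{Re}\zeta|\le1,\ |\operatorname{Im}\zeta|\le\pi/3\},$$

and we write $Y=\log\ell$. Thus $\operatorname{Re}\lambda>0$ if and only if $|\operatorname{Im}\zeta|<\pi/4$. Put $m=1+(\ell/r)^\mu$ and $\nabla^s\phi=\nabla\phi+(\nabla\phi)^\top$. With all integrals over $\mathbb R^2$, let

$$\|u\|_\pm=\|m^{\pm1}\nabla u\|+\ell^{-1}\|u\|,\qquad a_\lambda(u,\phi)=\lambda(u,\phi)+(\nabla u,\nabla\phi),\qquad b(u,\phi)=-\big(u,(\nabla^s\phi)V\big).$$

The form of $\lambda+L$ is $a_\lambda+b$ on $\{u\in H:u_K=0\}$. Hardy's inequality $\|r^{\mu-1}v\|\le\mu^{-1}\|r^\mu\nabla v\|$, applied to $\chi_\ell u$, gives $\|u/(mr)\|\le C\|u\|_-$. Hence

$$|a_\lambda(u,\phi)|\le C\|u\|_-\|\phi\|_+,\qquad|b(u,\phi)|\le C[V]\,\|u\|_-\|\phi\|_+ .\tag{2.5}$$

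**Lemma 2.3.** *For $u\in H$ we have $\|u\|_-\le C\sup\{|a_\lambda(u,\phi)|:\phi\in H,\ \|\phi\|_+\le1\}$, uniformly in $\ell$ and $\zeta$.*

*Proof.* Put $G=m^{-2}\nabla\bar u$ and $g=\ell^{-2}\bar u$. Let $\phi_0$ solve the Stokes resolvent problem in the whole plane with force $g-\operatorname{div}G$. Then $a_\lambda(u,\phi_0)\ge\frac12\|u\|_-^2$. We also have

$$\|\phi_0\|_+\le C(\|mG\|+\ell\|g\|)=C\|u\|_- .$$

To see this, rescale to $\ell=1$. The map $G\mapsto\nabla\phi_0$ is a Mikhlin multiplier, to which Stein's theorem applies. The contribution of $g$ to $\nabla\phi_0$ is bounded in $H^1\subset L^2(m^2dx)$.

The form $a_\lambda$ is uniformly coercive in the norm $\|v\|_0=\|\nabla v\|+\ell^{-1}\|v\|$. Let $\phi\in H$ solve $a_\lambda(v,\phi)=a_\lambda(v,\phi_0)$ for all $v\in H$. Since $\phi_0-\Pi_1(\phi_0-\langle\phi_0\rangle_1)$ belongs to $H$, Céa's lemma yields

$$\|\phi-\phi_0\|_0\le C\|\nabla\phi_0\|_{B_2}\le C\ell^{-\mu}\|\phi_0\|_+ .$$

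Now $m\le C\ell^\mu$ on $\Omega$, and $\nabla\phi=0$ on $K$. Therefore $\|\phi\|_+\le C\|\phi_0\|_+\le C\|u\|_-$, while $a_\lambda(u,\phi)\ge\frac12\|u\|_-^2$. ∎

Lastly, we recall the whole plane resolvent kernel (see [3, 5]). Multiplied by $4\pi$, it is

$$E_\lambda=2K_0(\sqrt\lambda\,r)I-2\lambda^{-1}\nabla^2\big(K_0(\sqrt\lambda\,r)+\log r\big),$$

where $K_0$ is the modified Bessel function. The expansions of $K_0$ at zero and at infinity give

$$\|E_\lambda\|_-\le C,\qquad|\nabla E_\lambda|\le C/r,\qquad\lim_{x\to0}\big(E_\lambda(x)+S(x/\ell)\big)=-\zeta I.\tag{2.6}$$

## 3. Proof of Theorem 1.1

The first two steps apply to every $V$ with $[V]\le\epsilon$, where $\epsilon$ is small.

### 1st step

We show that stationary solutions of the linearized problem are close to a Stokeslet at every large scale. Let $\mathcal B$ be a real linear differential operator on $\Omega$ with

$$|\mathcal B\Phi|\le C\epsilon\big(r^{-1}|\nabla\Phi|+r^{-2-2\mu}|\Phi|\big).\tag{3.1}$$

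By (2.1), $\|r^{1-\mu}\mathcal B\Phi\|\le C\epsilon\|\Phi\|_X$. A Neumann series extends the existence, uniqueness and estimate of Lemma 2.2 to

$$(\nabla\Phi,\nabla\psi)-(\mathcal B\Phi,\psi)=(g,\psi)-4\pi T\cdot\psi_K\qquad(\psi\in H_c).\tag{3.2}$$

Let $\Phi_T$ be the solution with $g=0$. It differs from the solution of (2.4) by $O(\epsilon|T|)$ in $X$. Define real matrices by

$$\mathsf U(y)T=\langle\Phi_T\rangle_{e^y},\qquad\mathsf D(y)=\mathsf U(y+1)-\mathsf U(y),$$

and let $w=\min(r/\ell,\ell/r)^\mu=e^{-\mu|y-Y|}$.

**Lemma 3.1.** *For each $\delta\in(0,1)$ there are $\epsilon_\delta,y_\delta>0$ such that, if $\epsilon\le\epsilon_\delta$ and $Y\ge y_\delta$, then*

$$\|w\nabla(\Phi_T-SD)\|\le\delta|D|,\qquad D=\mathsf D(Y)T .$$

*In particular, $\mathsf D(Y)$ is invertible.*

*Proof.* Write $\Phi=\Phi_T$, $N=\|w\nabla\Phi\|<\infty$ and $\mathcal E=\epsilon N+\ell^{-\mu}\|\nabla\Phi\|_{B_2}$. We first find $F\in\mathbb R^2$ with

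$$\|w\nabla(\Phi-SF)\|\le C\mathcal E.\tag{3.3}$$

On $\Omega$ we have $C^{-1}(\ell r)^{-\mu}\le w\le(r/\ell)^\mu$. So (3.1) and (2.1) give $\|wr\mathcal B\Phi\|\le C\epsilon N$. Let $\tilde h=(1-\chi)h$. By (2.2), the functions $p_n(\partial_y)\tilde h_n$ are the Fourier coefficients of a sum $\sum_{|j|\le2}\partial^jk_j$. Here the $k_j$ vanish for $y<0$, and $\|wk_j\|_{L^2(dy\,d\theta)}\le C\mathcal E$.

A symbol which is holomorphic and bounded on $|\operatorname{Re}s|\le\mu$, uniformly in $n$, defines consistent bounded operators on $e^{\pm\mu y}L^2$. Splitting $k_j$ at $y=Y$ shows that such an operator is also bounded for the weight $w$.

For $|n|\ne1$ we have $|p_n(s)|\ge c(1+|s|+|n|)^4$ on this strip. Hence these modes of $\tilde h$, with their derivatives up to order two, have total weighted norm at most $C\mathcal E$.

For $n=\pm1$ we have $p_n=s^2(s^2-4)$, and the same argument bounds $\|w\tilde h_n''\|_{L^2(dy)}$ by $C\mathcal E$. Hardy's inequality on each side of $Y$ then gives

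$$\|w(\tilde h_n'-\tilde h_n'(Y))\|_{L^2(dy)}\le C\mathcal E.$$

Since $re^{\pm i\theta}$ is linear in $x$, the Hessian of $r\tilde h_ne^{in\theta}$ involves only $\tilde h_n'$ and $\tilde h_n''$. Finally, the field $\nabla^\perp\big(r\log r\sum_{n=\pm1}\tilde h_n'(Y)e^{in\theta}\big)$ has the form $SF+\text{const}$. This proves (3.3).

Next we show that $\mathcal E$ is small compared with $N$. Let $2\le R\le\ell/2$, and test (3.2) with $\Pi_R\Phi$. Lemma 2.1 and (2.1) give

$$\|\nabla\Phi\|_{B_{2R}}^2\le C\log R\,\big(\|\nabla\Phi\|_{A_R}+\epsilon\|\nabla\Phi\|_{B_{2R}}\big)\|\nabla\Phi\|_{B_{2R}} .$$

If $\epsilon\log R$ is small, it follows that $\|\nabla\Phi\|_{B_2}\le C(\log R)(\ell/R)^\mu N$. Thus

$$\mathcal E\le C(\epsilon+R^{-\mu}\log R)N.$$

We also have $N\le\|w\nabla(\Phi-SF)\|+C|F|$ and $|D-F|\le C\|w\nabla(\Phi-SF)\|$. Choosing first $R$ large and then $\epsilon$ small proves the estimate. If $D=0$, the estimate gives $\Phi_T=0$, and so $T=0$. ∎

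### 2nd step

We now take $\mathcal B\Phi=(\nabla^s\Phi)V$, so that

$$(\nabla\psi,\nabla\Phi_T)+b(\psi,\Phi_T)=-4\pi T\cdot\psi_K\qquad(\psi\in H_c).\tag{3.4}$$

Put $\mathsf Z(Y)=\mathsf U(Y)\mathsf D(Y)^{-1}$. We relax the boundary condition by prescribing a force $F\in\mathbb C^2$ on the obstacle and leaving its velocity $u_K$ free. That is, for $f\in L^2$ we seek $u\in H$ with

$$a_\lambda(u,\phi)+b(u,\phi)=(f,\phi)+4\pi F\cdot\phi_K\qquad(\phi\in H).\tag{3.5}$$

**Lemma 3.2.** *Let $\delta\in(0,1)$. After decreasing $\epsilon_\delta$ and increasing $y_\delta$, the following holds for $\epsilon\le\epsilon_\delta$, $Y\ge y_\delta$ and $\zeta\in Q$. Problem (3.5) has a unique solution, and*

$$\|u\|_-\le C(|F|+\ell\|f\|),\tag{3.6}$$

$$\big|\mathsf D(Y)^{-\top}u_K-(\mathsf Z(Y)^\top-\zeta)F\big|\le\delta|F|+C\ell\|f\| .\tag{3.7}$$

*Proof.* Put $v=\Pi_1(E_\lambda F-\langle E_\lambda F\rangle_1)$. Then $E_\lambda F-v\in H$, and $\|v\|_-\le C\ell^{-\mu}|F|$ by (2.6). For $\phi\in H$ we have $a_\lambda(E_\lambda F,\phi)=4\pi F\cdot\phi_K$. Hence any solution satisfies

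$$a_\lambda(u-E_\lambda F+v,\phi)=(f,\phi)-b(u,\phi)+a_\lambda(v,\phi).$$

Lemma 2.3, (2.5) and (2.6) give

$$\|u-E_\lambda F\|_-\le C(\epsilon+\ell^{-\mu})|F|+C\ell\|f\|.\tag{3.8}$$

This proves (3.6) and uniqueness. Existence follows from the Fredholm alternative, because $b$ is a compact form on $H$.

For (3.7) we use a reciprocity identity. Let $U=\mathsf U(Y)T$ and $D=\mathsf D(Y)T$. Insert $\phi=\Pi_\ell(\Phi_T-U)$ in (3.5) and $\psi=\Pi_{\ell/2}u$ in (3.4). We have $\phi_K=-U$, and $\nabla\phi=\nabla\Phi_T$ on the support of $\psi$. Subtraction gives

$$4\pi\,T\cdot u_K=4\pi F\cdot U+\mathcal R(u,\Phi_T-U)+b(u-\psi,\phi)-(f,\phi),\tag{3.9}$$

where

$$\mathcal R(u,\Psi)=\lambda(u,\Pi_\ell\Psi)+\big(\nabla(u-\Pi_{\ell/2}u),\nabla\Pi_\ell\Psi\big).$$

If $\langle\Psi\rangle_\ell=0$, the Sobolev–Poincaré inequality gives

$$\|\Psi\|_{B_{2\ell}}\le C\|\nabla\Psi\|_{L^1(B_{2\ell})}\le C\ell\|w\nabla\Psi\|.$$

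The second integral in $\mathcal R$ extends only over $\ell/2<r<2\ell$. Therefore $|\mathcal R(u,\Psi)|\le C\|u\|_-\|w\nabla\Psi\|$. In the same way, the last two terms of (3.9) are bounded by $C(\epsilon\|u\|_-+\ell\|f\|)|D|$.

Let $\Psi_0=S(\cdot/\ell)D$. By (3.8), and Lemma 3.1 with a parameter $\delta'$, replacing $\mathcal R(u,\Phi_T-U)$ by $\mathcal R(E_\lambda F,\Psi_0)$ causes an error of at most

$$C\big((\delta'+\epsilon+\ell^{-\mu})|F|+\ell\|f\|\big)|D|.$$

It remains to evaluate $\mathcal R(E_\lambda F,\Psi_0)$. For smooth fields, $\mathcal R(u,\Psi)=a_\lambda(u,\Pi_\ell\Psi)-(\nabla\Pi_{\ell/2}u,\nabla\Psi)$. So for a mollifier $\varphi$ with small support,

$$\mathcal R(\varphi*E_\lambda F,\varphi*\Psi_0)=4\pi\int\varphi\;\big[\varphi*(F\cdot\Psi_0+D\cdot E_\lambda F)\big]\,dx .$$

Let $\varphi$ tend to the Dirac mass. By the symmetry of $S$ and (2.6), we obtain $\mathcal R(E_\lambda F,\Psi_0)=-4\pi\zeta F\cdot D$. Since $D\in\mathbb R^2$ is arbitrary and $U=\mathsf Z(Y)D$, (3.7) follows. ∎

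For $f=0$ we write $u_K=\mathsf G(\lambda)F$. The matrix $\mathsf G(\lambda)$ is holomorphic in $\lambda$ and real for real $\lambda$. By (3.7),

$$\big|\mathsf D(Y)^{-\top}\mathsf G(\lambda(\ell,\zeta))-(\mathsf Z(Y)^\top-\zeta)\big|\le\delta\qquad(\zeta\in Q).\tag{3.10}$$

If $\mathsf G(\lambda)F=0$ with $F\ne0$, then $u\ne0$ and $u_K=0$. Thus *every zero of $\det\mathsf G$ is an eigenvalue of $-L$.*

### 3rd step

From now on $V$ is as in Theorem 1.1. We take $\mu=\min(1/4,\kappa/2)$ and $\epsilon=|\alpha|+|\gamma|+[W]_\kappa+[V]\le C\epsilon_0$. Constants may also depend on $\kappa$ and $\nu$. We have $L^*=P(-\Delta-\mathcal B^*)$ and $L=P(-\Delta-\mathcal B^\circ)$ on $\operatorname{Dom}(L)$, where

$$\mathcal B^*\Phi=(\nabla^s\Phi)V,\qquad\mathcal B^\circ\Phi=-V^\perp\operatorname{curl}\Phi-\Phi^\perp\operatorname{curl}W .$$

Both operators satisfy (3.1). Let $\eta$ be the small root of $\eta(\eta+2+\gamma)=i\alpha-\gamma$. Then $0<|\eta|\le C\epsilon$, and

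$$\frac1\eta=\frac{2+\gamma}{i\alpha-\gamma}+\frac12+O(\epsilon),\qquad\tilde\beta:=2\operatorname{Re}\frac1\eta=\beta+O\big(\epsilon(1+|\beta|)\big).\tag{3.11}$$

In the next lemma real vectors are identified with complex numbers.

**Lemma 3.3.** *Let $\mathcal B=\mathcal B^*$. For each $T$ there is $c_1=T+O(\epsilon|T|)$ such that, uniformly in $y\ge0$,*

$$\mathsf U(y)T=\mathsf Cc_1+\frac{e^{\eta y}-1}{\eta}c_1+O(\epsilon|c_1|),\qquad\mathsf D(y)T=e^{\eta y}c_1+O(\epsilon|e^{\eta y}c_1|).$$

*The same holds for $\mathcal B=\mathcal B^\circ$, with $-\bar\eta$ in place of $\eta$.*

*Proof.* Let $\Phi_T=\nabla^\perp\Psi$. Since $V_{\alpha,\gamma}$ is solenoidal and irrotational, $(\nabla^s\Phi_T)V_{\alpha,\gamma}$ equals $\nabla^\perp(V_{\alpha,\gamma}\cdot\nabla\Psi)$ up to a gradient. Moving this term to the left replaces $\Delta^2$ by $\Delta(\Delta+V_{\alpha,\gamma}\cdot\nabla)$. In (2.2) it replaces $p_{-1}$ by

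$$\tilde p(s)=s(s-2)\big(s^2+(2+\gamma)s+\gamma-i\alpha\big)=s(s-2)(s-\eta)(s+2+\gamma+\eta).$$

The remaining force $g=(\nabla^s\Phi_T)W$ satisfies $\|r^{1+\mu}g\|\le C\epsilon|T|$. By (2.3), the function $U=\mathsf U(y)T$ solves

$$\tilde p(\partial_y)U=\sum_{j\le2}\partial_y^jk_j\quad(y>0),\qquad\|e^{\mu y}k_j\|_{L^2(0,\infty)}\le C\epsilon|T| .$$

On the line $\operatorname{Re}s=-\mu$ we have $|\tilde p(s)|\ge c(1+|s|)^4$. Extending $k_j$ by zero, we obtain a particular solution $U_p$ with $\|e^{\mu y}U_p\|_{H^2(\mathbb R)}\le C\epsilon|T|$. The mode $e^{2y}$ is excluded by (2.1). Hence

$$U(y)=c_0+c_1\frac{e^{\eta y}-1}\eta+c_2e^{-(2+\gamma+\eta)y}+O(\epsilon e^{-\mu y}|T|).$$

On $[0,1]$ the three homogeneous solutions differ by $O(\epsilon)$ from the independent functions $1,y,e^{-2y}$. On the same interval, $U=(y+\mathsf C)T+O(\epsilon|T|)$ by Lemma 2.2. Therefore $c_0-\mathsf CT$, $c_1-T$ and $c_2$ are all $O(\epsilon|T|)$. Since $|\eta|\le\mu$, both formulas follow.

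For $\mathcal B^\circ$ the operator is $(\Delta-V_{\alpha,\gamma}\cdot\nabla)\Delta$, with symbol $s(s+2)(s+\bar\eta)(s-2-\gamma-\bar\eta)$. The terms containing $W$ obey the same bound by (2.1), and the argument is unchanged. ∎

Let $\mathsf J(z)$ be the real matrix of multiplication by $z\in\mathbb C$, and put $z(Y)=(1-e^{-\eta Y})/\eta$. Since $c_1=(1-\eta z(Y))e^{\eta Y}c_1$, Lemma 3.3 gives

$$\big|\mathsf Z(Y)-\mathsf C-\mathsf J(z(Y))\big|\le C\epsilon(1+|z(Y)|).\tag{3.12}$$

In an eigenbasis of $\mathsf C$ we compute

$$\det\big(\mathsf C+\mathsf J(z)-\zeta\big)=(c_\Omega+\operatorname{Re}z-\zeta)^2+(\operatorname{Im}z)^2-d^2.\tag{3.13}$$

*The unstable case.* Let $|\beta|\le\beta_\Omega-\nu$. Then $0<\gamma\le\alpha^2$, so $\operatorname{Im}(1/\eta)=-2/\alpha+O(\epsilon)$. The number $\omega=(d^2-\pi^2\beta^2)^{1/2}$ is real or purely imaginary. It satisfies $|\operatorname{Im}\omega|\le\pi/4-2\tau$ for some $\tau=\tau(\Omega,\nu)>0$.

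Choose $k=\pm1$ with $\operatorname{Re}(2\pi ik/\eta)>0$, and put

$$Y=\operatorname{Re}(2\pi ik/\eta)-c_\Omega-\operatorname{Re}\omega=4\pi/|\alpha|+O(1).$$

Then $Y-2\pi ik/\eta=-c_\Omega-\operatorname{Re}\omega-i\pi k\tilde\beta$ is bounded. Hence

$$z(Y)=-c_\Omega-\operatorname{Re}\omega-i\pi k\beta+O(\epsilon).$$

For any fixed $\delta$ we have $Y\ge y_\delta$ once $\epsilon_0$ is small. By (3.10), (3.12) and (3.13),

$$\frac{\det\mathsf G(\lambda(\ell,\zeta))}{\det\mathsf D(Y)}=(\zeta+\operatorname{Re}\omega)^2-\omega^2+O(\delta+\epsilon)\qquad(\zeta\in Q).$$

One root of the polynomial is $i\operatorname{Im}\omega$. Of the circles about this root with radii $\tau/2$ and $\tau$, at least one has distance $\ge\tau/4$ from both roots. For small $\delta$ and $\epsilon$, Rouché's theorem gives a zero of $\det\mathsf G$ with $|\zeta-i\operatorname{Im}\omega|<\tau$. The corresponding eigenvalue satisfies $|\arg\lambda|\le\pi/2-2\tau$, and $|\lambda|$ is comparable to $e^{-2Y}$. This proves (ii).

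*The stable case.* Let $|\beta|\ge\beta_\Omega+\nu$. Choose $\tau\in(0,\pi/12]$ with

$$\pi^2(\beta_\Omega+\nu/2)^2-d^2\ge(\pi/4+2\tau)^2.$$

We claim that there are $M$ and $C$, independent of $\epsilon$, such that

$$|(\mathsf Z(Y)-\zeta)^{-1}|\le C\qquad\text{for }Y\ge M+1,\quad\zeta\in i\mathbb R,\quad|\zeta|\le\pi/4+\tau.\tag{3.14}$$

Since $\mathsf J(z)/|z|$ is orthogonal, (3.12) proves this when $|z(Y)|\ge M$, for a large $M=M(\Omega)$. Suppose that $|z(Y)|\le M$. Taking logarithms in $e^{-\eta Y}=1-\eta z(Y)$ gives

$$z(Y)=Y-2\pi ik/\eta+O(\epsilon)$$

for some integer $k$. As $Y\ge M+1$, we have $k\ne0$. Thus

$$|\operatorname{Im}z(Y)|\ge\pi|\tilde\beta|-C\epsilon\ge\pi(\beta_\Omega+\nu/2).$$

Both roots of (3.13) then have imaginary part at least $\pi/4+2\tau$ in modulus, so the determinant is at least $\tau^2$ in modulus. The matrix is bounded, and (3.14) follows from (3.12).

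Now let $u\in\operatorname{Dom}(L)$ and $(\lambda+L)u=f$. The functional $a_\lambda(u,\phi)+b(u,\phi)-(f,\phi)$ on $H$ vanishes when $\phi_K=0$. Hence $u$ solves (3.5) for some $F$, with $u_K=0$. Fix $\delta$ small compared with the reciprocal of the constant in (3.14). Then (3.7) gives $|F|\le C\ell\|f\|$, and (3.6) gives

$$|\lambda|\,\|u\|\le C\|f\|\qquad(|\arg\lambda|\le\pi/2+2\tau)\tag{3.15}$$

for $0<|\lambda|\le\lambda_0$, where $\lambda_0$ is independent of $\epsilon$.

For $|\lambda|\ge\lambda_0$ and small $\epsilon$, the form $a_\lambda+b$ is uniformly coercive, because $|b(u,\bar u)|\le C\epsilon\|u\|\|\nabla u\|$. These $\lambda$ therefore belong to the resolvent set and satisfy (3.15). By continuation, the whole sector belongs to the resolvent set. So $e^{-tL}$ and $e^{-tL^*}$ are bounded analytic semigroups on $L^2_\sigma$.

### 4th step

It remains to estimate the gradient in case (i). Note that $\operatorname{Re}\eta\ne0$ there, since $\tilde\beta\ne0$.

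**Lemma 3.4.** *Let $\operatorname{Re}\eta\ne0$, and let $L^\#$ be $L$ or $L^*$. For all $u\in\operatorname{Dom}(L)$ and $\ell>0$,*

$$\|\nabla u\|\le C|\operatorname{Re}\eta|^{-1/2}N,\qquad N=\ell\|L^\#u\|+\ell^{-1}\|u\| .$$

*Proof.* For bounded $\ell$ this follows from $\|\nabla u\|^2\le\|L^\#u\|\|u\|+C\|u\|\|\nabla u\|$. Let $\ell$ be large. We may assume that $u$ is real. Write $-\Delta u-\mathcal Bu+\nabla p=L^\#u$ with the appropriate $\mathcal B$. Interior estimates on disks of radius $\ell/2$ give

$$\ell\|\nabla^2u\|_{\{r>\ell\}}+\|\nabla u\|_{\{r>\ell\}}+\ell\|\nabla p\|_{\{r>\ell\}}\le CN.$$

Normalize $p$ to have mean zero on $A_\ell$. The pair $(\Pi_\ell u,\chi_\ell p)$ solves the same system with a force $g$ supported in $\overline{B_{2\ell}}$, and $\ell\|g\|\le CN$. Therefore $\Pi_\ell u$ solves (3.2) for some $T$, and

$$\Pi_\ell u=v+\Phi_T,\qquad\|v\|_X\le C\ell^{-\mu}N .$$

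In particular $\|\nabla v\|_{B_\ell}\le CN$. Since $\Phi_T=-v$ for $r>2\ell$, (2.1) gives

$$|\mathsf U(Y+1)T|+|\mathsf D(Y+1)T|\le CN.$$

Let $\eta'$ be $\eta$ or $-\bar\eta$, as in Lemma 3.3. That lemma gives $|e^{\eta'Y}c_1|\le CN$. It also gives $\eta'\mathsf U(y)T=e^{\eta'y}c_1-c_1+O(\epsilon|c_1|)$, so $|c_1|\le CN$ as well.

Apply Lemma 3.1 with $\delta=1/2$ on each ring $e^j<r<e^{j+1}$ with $j\ge y_{1/2}$, and use $\|\Phi_T\|_X\le C|T|$ on the remaining ball. We obtain

$$\|\nabla\Phi_T\|_{B_\ell}^2\le C\sum_{0\le j\le Y}|e^{\eta'j}c_1|^2\le C|\operatorname{Re}\eta|^{-1}N^2 .\qquad∎$$

Taking $\ell=t^{1/2}$ gives $\|\nabla e^{-tL^\#}f\|\le Ct^{-1/2}\|f\|$, where $C$ now depends on $V$. The Gagliardo–Nirenberg inequality gives the $L^2$-$L^r$ estimates for both semigroups. Duality gives the $L^q$-$L^2$ estimate for $e^{-tL}P$. Composing these estimates at time $t/2$ proves (i), and Theorem 1.1 is established.

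## 4. Proof of Theorem 1.2

We write $V=V^\epsilon$, take $\mu=1/4$, and rotate the coordinates so that $\theta_0=0$. Put $t_1=4\pi/|a|$. In this section constants may depend on the sequence, but not on $\epsilon$ or $\delta$.

### 1st step

We show that the axis of the stresslet turns slowly as $\log r$ increases. Let $y_0=\log R_0+1$.

**Lemma 4.1.** *As $\epsilon\to0$, uniformly for $y_0\le y\le2t_1/\epsilon$,*

$$\epsilon^{-1}rV=a\,e_\theta+\sigma\cos(2\theta-a\epsilon y/2)\,e_r+O(e^{-y/2})+o(1).$$

*Proof.* The flux is zero, so $V=\nabla^\perp\Psi$ with $\Psi=\sum\Psi_n(y)e^{in\theta}$. Thus $rV_\theta=\Psi_y$ and $rV_r=-\Psi_\theta$. By interior regularity, every $(y,\theta)$-derivative of $\Psi$ of positive order is $O(\epsilon)$ for $y\ge y_0$. With $\varpi=\Psi_{yy}+\Psi_{\theta\theta}$, the vorticity equation reads

$$(\partial_y^2-n^2)\big((\partial_y-2)^2-n^2\big)\Psi_n=\mathcal N_n,\qquad\mathcal N=\Psi_y\varpi_\theta-\Psi_\theta(\varpi_y-2\varpi).\tag{4.1}$$

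All derivatives of $\mathcal N$ are $O(\epsilon^2)$.

Put $\varrho(y)=\epsilon^2+\epsilon e^{-y/2}$. Suppose that $v$ is bounded, $j$ is a nonzero integer, $|v(y_0)|\le M\epsilon$ and $|v'-jv|\le M\varrho$. Then $|v|\le CM\varrho$. Indeed, one integrates from infinity if $j>0$, and from $y_0$ if $j<0$.

We use this to remove, one at a time, the factors of (4.1) with nonzero roots. Zero is a root only for $n=0$, where it is double, and for $n=\pm2$, where it is simple. Hence $\Psi_0''$, $\Psi_{\pm2}'$ and the other $\Psi_n$ are $O(\varrho)$. The same holds for their derivatives, with rapid decay in $n$.

With $\Xi=2\operatorname{Re}(\Psi_2e^{2i\theta})$, it follows that

$$\mathcal N=-4\Psi_0'\,\Xi_\theta-8\,\Xi\,\Xi_\theta+O(\epsilon\varrho).$$

The second term contains only the modes $\pm4$. Define

$$\Gamma=\tfrac14(\partial_y-2)^2\Psi_0'=\Psi_0'+O(\varrho),\qquad\Sigma=\tfrac1{16}(\partial_y-4)(\partial_y^2-4)\Psi_2=\Psi_2+O(\varrho).$$

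For $n=0$ and $n=2$, equation (4.1) becomes

$$\Gamma'=O(\epsilon\varrho),\qquad\Sigma'=-\tfrac i2\Gamma\Sigma+O(\epsilon\varrho).$$

The errors have integral $O(\epsilon^2)$ over $[y_0,2t_1/\epsilon]$. For the Stokes flow (1.1) the same two expressions are constant, equal to $a$ and $i\sigma/4$. Therefore $\Gamma(y_0)/\epsilon\to a$ and $\Sigma(y_0)/\epsilon\to i\sigma/4$. Integrating the two equations proves the lemma. ∎

### 2nd step

We find the limit of $\epsilon\mathsf U$ for $\mathcal B\Phi=(\nabla^s\Phi)V$. Fix a small $\delta$, and an integer $j_0\ge\max(y_\delta,y_0)$ with $e^{-j_0/2}\le\delta$. For integers $j\ge j_0$, let $D_j=\mathsf D(j)T$. Testing (3.2) with $\Pi_{e^j}$ applied to constant vectors, and using Lemma 3.1, we obtain

$$D_j=T-\frac1{4\pi}\int_{r<e^j}(\nabla^s\Phi_T)V\,dx+O\big((\delta+\epsilon)|D_j|\big).\tag{4.2}$$

A direct computation gives

$$\big(\nabla^s(SD)\big)V=\frac2r\,(e_r\cdot D)\,(V_re_r-V_\theta e_\theta).$$

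Identify vectors with complex numbers, and put $\mathsf B(t)D=\frac{ia}2D-\frac\sigma4e^{iat/2}\bar D$. Apply Lemmas 3.1 and 4.1 on each ring $e^k<r<e^{k+1}$, and average in $\theta$. For small $\epsilon$ and $j_0\le j\le t_1/\epsilon$, (4.2) becomes

$$D_j=T+\epsilon\sum_{j_0\le k<j}\big(\mathsf B(\epsilon k)D_k+O(\delta|D_k|)\big)+O\big(\delta|D_j|+\delta|T|\big).$$

Let $\widehat D$ solve $\widehat D'=\mathsf B(t)\widehat D$ with $\widehat D(0)=T$. The discrete Gronwall inequality gives $|D_j-\widehat D(\epsilon j)|\le C\delta|T|$ for small $\epsilon$. Moreover,

$$\mathsf U(j)T=\mathsf U(j_0)T+\sum_{j_0\le k<j}D_k,$$

and (3.10) gives $\mathsf G(\lambda(e^j,0))^\top=\mathsf U(j)+O(|\mathsf D(j)|)$. Since $\delta$ is arbitrary, we conclude that for each $t\in(0,t_1]$

$$\epsilon\,\mathsf G\big(\lambda(e^{\lfloor t/\epsilon\rfloor},0)\big)^\top\longrightarrow\mathsf M(t),\qquad\text{where }\ \mathsf M(t)T=\int_0^t\widehat D(t')\,dt'.\tag{4.3}$$

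This limit is explicit. Let $s=at/4$, $\varsigma=\sigma/a\ne0$ and $\omega=(1-\varsigma^2)^{1/2}\in[0,1)\cup i\mathbb R$. We read $\omega^{-1}\sin\omega s$ as $s$ if $\omega=0$. Then

$$\widehat D=e^{is}\Big(T\cos\omega s+\frac{\sin\omega s}\omega\,(iT-\varsigma\bar T)\Big).$$

Hence $\mathsf M(t)T=\frac4a(m_1T+m_2\bar T)$, where

$$m_1=e^{is}\,\frac{\sin\omega s}\omega,\qquad m_2=\frac1\varsigma\Big(1-e^{is}\Big(\cos\omega s-i\,\frac{\sin\omega s}\omega\Big)\Big).$$

We have $\det\mathsf M=16a^{-2}(|m_1|^2-|m_2|^2)$. This is positive for small $t>0$, since $\mathsf M(t)=tI+O(t^2)$. At $t=t_1$ we have $s=\pm\pi$, and

$$\det\mathsf M(t_1)=-\frac{32}{\sigma^2}\,(1+\cos\pi\omega)<0 .$$

By (4.3), for small $\epsilon$ the real continuous function $\det\mathsf G(\lambda)$ changes sign on an interval of positive $\lambda$ covered by Lemma 3.2. Its zero there is an eigenvalue of $-L$.

### 3rd step

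For the examples we truncate the spiral solutions of Guillod and Wittwer [8]. We recall a construction of the small ones. Let $v$ be even and $\pi$-periodic with mean zero, and put

$$\Psi=4ky+\int_0^{\theta-ky}v(\xi)\,d\xi .$$

Equation (4.1) holds provided that

$$(1+k^2)v''+4v=v^2-\frac1\pi\int_0^\pi v^2\,d\xi .$$

Regard $k^2$ as a real parameter. At $k^2=0$, $v=0$, the kernel of the linearization is spanned by $\cos2\xi$, and its eigenvalue $-4k^2$ crosses zero transversally. The theorem on bifurcation from a simple eigenvalue [4] gives a smooth branch of nontrivial solutions. Comparing powers of the amplitude $\epsilon$, we find

$$v=\epsilon\cos2\xi-\frac{\epsilon^2}{24}\cos4\xi+O(\epsilon^3),\qquad k^2=\frac{\epsilon^2}{96}+O(\epsilon^3).$$

So we may take $k>0$. The pressure is single valued, because the circular means of the vorticity and of its product with the radial velocity both vanish.

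Now put $V^\epsilon=\nabla^\perp((1-\chi)\Psi)$, and multiply the pressure by $1-\chi$. This flow vanishes near $\partial\Omega$ and satisfies $[V^\epsilon]=O(\epsilon)$. Its force is supported in $A_1$ and is $O(\epsilon)$ with all derivatives. The limit (1.1) has $a=1/\sqrt6$ and $\sigma=-1$. Theorem 1.2 is proved.

## 5. Proof of Theorem 1.3

For (i) we use Kato's estimates [15], followed by the density argument of [22, Section 4]. Put

$$\mathcal K_t(u)=\sup_{0<s\le t}\big(\|u(s)\|+s^{1/2}\|\nabla u(s)\|\big).$$

For $s\le t$ we have

$$\|u\cdot\nabla v(s)\|_{4/3}\le\|u(s)\|_4\|\nabla v(s)\|\le Cs^{-3/4}\mathcal K_t(u)\mathcal K_t(v).$$

First let $u_0\in C_{0,\sigma}^\infty(\Omega)$. Then $\mathcal K_t(u)$ is finite, continuous in $t$, and tends to $\|u_0\|$ as $t\to0$. Theorem 1.1 with $q=4/3$, applied to (INT), gives

$$\mathcal K_t(u)\le C\|u_0\|+C\mathcal K_t(u)^2 .$$

For small $\|u_0\|$, continuity implies $\mathcal K_\infty(u)\le2C\|u_0\|$. The same estimate for the difference of two such solutions gives

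$$\mathcal K_\infty(u-\tilde u)\le C\|u_0-\tilde u_0\|.\tag{5.1}$$

Both bounds extend by approximation to all small data in $L^2_\sigma$.

For $u_0\in C_{0,\sigma}^\infty(\Omega)$ we may also estimate the linear term with $q=8/5$. Since $s^{-7/8}$ is integrable at zero,

$$\mathcal K_t(s^{1/8}u)\le C\|u_0\|_{8/5}+C\mathcal K_t(u)\,\mathcal K_t(s^{1/8}u).$$

The last term is absorbed when $\|u_0\|$ is small. Thus $\|u(t)\|+t^{1/2}\|\nabla u(t)\|=O(t^{-1/8})$ for these data. Density and (5.1) now give (i).

For (ii) we use the standard bootstrap from linear to nonlinear instability (compare [10, Section 5.1]). Outside $(-\infty,0]$ the spectrum of $-L$ consists of isolated eigenvalues, and $L$ is sectorial. So there is an eigenvalue $\lambda$ with maximal real part $\Lambda>0$. The growth bound of an analytic semigroup equals its spectral bound. Together with short time smoothing, this gives

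$$\|e^{-tL}Pg\|_{H^1}\le C(1+t^{-3/4})e^{3\Lambda t/2}\|g\|_{4/3}.$$

Let $\varphi$ be an eigenfunction, chosen real if $\lambda$ is real. If $\lambda$ is not real, then $\operatorname{Re}\varphi$ and $\operatorname{Im}\varphi$ are linearly independent. In both cases, after normalization, $v(t)=\operatorname{Re}(e^{\lambda t}\varphi)$ satisfies

$$c_0e^{\Lambda t}\le\|v(t)\|\le\|v(t)\|_{H^1}\le e^{\Lambda t}$$

for some $c_0\in(0,1]$.

Take $u_*=v(0)$ and $u_0=\delta u_*$. As long as $\|u(s)\|_{H^1}\le2\delta e^{\Lambda s}$ on $[0,t]$, equation (INT) and the bound $\|u\cdot\nabla u\|_{4/3}\le C\|u\|_{H^1}^2$ give

$$\|u(t)-\delta v(t)\|_{H^1}\le C_1(\delta e^{\Lambda t})^2 .$$

By continuity this remains valid up to the time at which $\delta e^{\Lambda t}=c_0/(2C_1)$. At that time $\|u(t)\|\ge c_0^2/(4C_1)$, a bound independent of $\delta$. This proves Theorem 1.3.
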